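\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{enumitem}
\usepackage[a4paper,left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}

\title{Non-amenable topological full groups\\ without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\acts}{\curvearrowright}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
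\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\maketitle

\begin{abstract}
We construct a minimal free subshift over $\Z^2$ whose topological full group is non-amenable and has no non-abelian free subgroup. This settles a question left open by Sz\H{o}ke's Tits alternative for topological full groups. More generally, let $G$ be a countable group that is neither locally finite nor virtually cyclic. If the full group of a minimal free Cantor action of $G$ has no free subgroups, then we can make it non-amenable, without creating free subgroups, by passing to a minimal extension. We also extend Sz\H{o}ke's alternative from finitely generated groups to all groups.
\end{abstract}

\section{Introduction}

\noindent Suppose that a group $G$ acts by homeomorphisms on a compact Hausdorff space $C$. The homeomorphisms of $C$ that agree near every point with some element of $G$ form the \emph{topological full group} $[[G\acts C]]$. We are interested in \emph{minimal} actions, those in which all orbits are dense. Throughout, a \emph{free subgroup} means a non-abelian one.

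For $G=\Z$ these groups were studied by Giordano, Putnam and Skau \cite{GPS99}, and Juschenko and Monod \cite{JM13} proved that they are amenable for minimal Cantor systems. In contrast, Elek and Monod \cite{EM13} found a free subgroup in the full group of a minimal free Cantor $\Z^2$-system.

Sz\H{o}ke \cite{Sz18} extended these two results to a Tits alternative for finitely generated $G$. If $G$ is virtually cyclic, then all its minimal actions have amenable full groups. Otherwise the full group of some minimal free Cantor action has a free subgroup. Further examples with free subgroups, coming from subshifts with a specification property along a cyclic subgroup, are due to Kerr and Tucker-Drob \cite{KTD19}; see also \cite{KP26}.

Sz\H{o}ke's theorem is an alternative for the acting group. As she points out \cite[Remark 1.1]{Sz18}, it leaves open whether the full group of an individual minimal action can be non-amenable and still have no free subgroups. Our main result is that this happens, already for $\Z^2$.

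\begin{thm}\label{thm:A}
Let $G$ be a countable residually finite group without free subgroups, which is neither locally finite nor virtually cyclic. Then there is a minimal free $G$-subshift $\Sigma$ such that $[[G\acts\Sigma]]$ is non-amenable and has no free subgroups.
\end{thm}

Residual finiteness serves to provide a starting point for the following theorem.

\begin{thm}\label{thm:B}
Let $G$ be a countable group which is neither locally finite nor virtually cyclic, and let $G\acts X$ be a minimal free action on a Cantor space.
\begin{enumerate}[nolistsep,label=(\alph*)]
\item $X$ has a minimal Cantor extension whose full group has a free subgroup.
\item If $[[G\acts X]]$ has no free subgroups, then $X$ has a minimal Cantor extension whose full group is non-amenable and has no free subgroups.
\end{enumerate}
\end{thm}

Part (a) is much easier than part (b). It removes finite generation from the alternative of \cite{Sz18}, from which we quote the virtually cyclic case.

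\begin{thm}\label{thm:C}
Let $G$ be any group. If $G$ is locally finite or virtually cyclic, then every minimal action of $G$ on a compact Hausdorff space has an amenable full group. Otherwise $G$ has a minimal free action on a compact Hausdorff space, which is a Cantor space if $G$ is countable, whose full group has a free subgroup.
\end{thm}

\begin{remark} We comment on the scope of these results.
\begin{itemize}[nolistsep]
\item The conditions on $G$ and on $[[G\acts X]]$ in Theorem \ref{thm:B}(b) are necessary, by Theorem \ref{thm:C} and because $[[G\acts X]]$ embeds in the full group of every extension. We do not know whether every countably infinite amenable group has an action $X$ as in (b).
\item The content of Theorem \ref{thm:A} lies in the case of amenable $G$. For a non-amenable residually finite torsion group \cite{Ers08}, a profinite action already has a non-amenable full group without free subgroups.
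\item For $G=\Z^d$, $d\geq2$, the derived subgroup of $[[G\acts\Sigma]]$ in Theorem \ref{thm:A} is the alternating full group (by work of Matui, see \cite[Section 3]{Sca21}), which is simple and finitely generated \cite{Nek19}. It too is non-amenable and has no free subgroups.
\end{itemize}
\end{remark}

The main new ingredient is a non-minimal $\Z$-subshift, constructed in Section \ref{sec:nonamen}, on whose orbits two copies of $(\Z/2\Z)^{25}$ generate a non-amenable group. The generators act as in Nekrashevych's fragmentations of dihedral groups \cite{Nek18}. To prove non-amenability we alternate two steps: a substitution, which loses a bounded factor in an isoperimetric constant, and random linear hashing \cite{ILL89}, which wins it back. This scheme is modelled on Dinur's gap amplification \cite{Din07}.

In Section \ref{sec:nofree} we rule out free subgroups. We use stabilizers of half-lines as in \cite{JM13}, a Gaussian estimate as in \cite{MB14}, and a compactness argument in the spirit of \cite{Nek10}. In Section \ref{sec:B} we write the words of the subshift along sparse geodesics in the orbits of $G$, giving priority to the longer ones. This way of placing words comes from \cite{Sz18}, where it is credited to Terpai. Here it has to be combined with a diagonal argument that controls the entire full group.

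\section{Preliminaries}

Intervals $[i,j]$ consist of integers, and $0\in\N$. Minimal sets are non-empty. For a finite set $\cC$, the group $G$ acts on $\cC^G$ by $(hc)(g)=c(gh)$, and a \emph{subshift} is a closed invariant subset. For $G=\Z$ we write $(\sigma y)_j=y_{j+1}$.

If $G\acts C$ is free, then each $\varphi\in[[G\acts C]]$ has a unique \emph{cocycle}, that is, a locally constant map $f\colon C\to G$ with $\varphi(x)=f(x)x$. In particular the set of points moved by $\varphi$ is clopen. An \emph{extension} of $C$ is a compact $G$-space with a continuous equivariant map onto $C$. It is again free, and pulling back cocycles embeds $[[G\acts C]]$ in its full group.

\begin{notation}
We denote by $F$ the free group on $a,b$, and call $a^{\pm1},b^{\pm1}$ its \emph{generators}.
\end{notation}

Every non-trivial normal subgroup of $F$ contains a free group of rank two. Two non-trivial normal subgroups intersect non-trivially, since otherwise they would commute and $F$ would contain $\Z^2$. Hence so does any finite number of them. It follows that a finite product of groups without free subgroups has no free subgroups.

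\subsection*{Geodesics}

Let $G$ be countable and not locally finite. Fix a finite symmetric set $S\not\ni e$ generating an infinite subgroup $H$. Fix also a symmetric subadditive function $|\cdot|\colon G\to\N$ that vanishes only at $e$, equals $1$ on $S$, and has finite balls $B_r=\{g:|g|\leq r\}$. A weighted word length will do. Put $\dd(g,h)=|gh^{-1}|$.

A \emph{geodesic} is a sequence $(p_i)$ in $G$, indexed by an interval, such that $p_jp_i^{-1}$ lies in $H$ and has $S$-length $|i-j|$ for all $i,j$. Bi-infinite geodesics exist because $H$ is infinite. Let $\lambda(r)$ be the largest $S$-length of an element of $B_r\cap H$. Along a geodesic we have $\dd(p_i,p_j)\leq|i-j|$, and
\begin{equation}\label{eq:proper}
\dd(p_i,p_j)\leq r\quad\Longrightarrow\quad |i-j|\leq\lambda(r).
\end{equation}
The next lemma adapts one from \cite[Section 5]{Sz18}.

\begin{lemma}\label{le:escape}
Assume in addition that $G$ is not virtually cyclic. For every $r$ there is $K(r)$ such that for every geodesic $P$ and every $g\in G$, some $h\in G$ satisfies $\dd(g,h)\leq K(r)$ and $\dd(h,P)>r$.
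\end{lemma}

\begin{proof}
Otherwise $r$-neighborhoods of geodesics contain arbitrarily large balls. Move the center of such a ball onto the geodesic and translate on the right. We obtain, for every $k$, a geodesic $P=(p_i)$ with $p_0=e$ and $B_k\subseteq B_rP$. As $P\subseteq H$, we get $G=B_rH$, so $H$ has finite index.

An element of $H$ of $S$-length at most $k$ has the form $gp_i$ with $g\in B_r\cap H$, and then $|i|\leq k+\lambda(r)$. So $H$ has linear growth, and is therefore virtually cyclic \cite{Jus71}. Then $G$ is virtually cyclic too, a contradiction.
\end{proof}

\section{A non-amenable group acting on lines}\label{sec:nonamen}

\subsection{Definition of the subshift}

Consider the vector spaces
\[U=\mathbf{F}_2^{22},\qquad V=\mathbf{F}_2^3\oplus U,\qquad W=U\oplus U\]
over the field with two elements. We write elements of $V$ as $v=(v_0,v_1,v_2,u)$, and let $e_0,e_1,e_2$ be the standard basis of the first summand. Let $\cL$ be the set of all linear maps $W\to V$. Our alphabet $\cA$ is the dual space of $V$.

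\begin{definition}\label{def:lines}
Let $\Lambda=V*V$, and let $\beta_0,\beta_1\colon V\to\Lambda$ be the inclusions of the two factors. Each $y\in\cA^\Z$ defines an action of $\Lambda$ on $\Z$, the \emph{$y$-action}: the element $\beta_i(v)$ exchanges $j$ and $j+1$ whenever $j\equiv i\pmod2$ and $y_j(v)=1$, and fixes all other points. For a subshift $Y\subseteq\cA^\Z$, let $\Gamma(Y)$ be the quotient of $\Lambda$ by the common kernel of the $y$-actions, $y\in Y$.
\end{definition}

The following observation goes back to van Douwen \cite{vD90}.

\begin{lemma}\label{le:full}
$\Gamma(\cA^\Z)=\Lambda$.
\end{lemma}

\begin{proof}
A reduced word has the form $\beta_{i+k-1}(v^{k-1})\cdots\beta_i(v^0)$, with indices modulo $2$ and all $v^j\neq0$. If $y_{i+j}(v^j)=1$ for all $j$, then this word sends $i$ to $i+k$.
\end{proof}

For $L\in\cL$, let $\tau_L$ be the substitution that replaces $\chi\in\cA$ by the word $\chi_0\chi_1\chi_2$, where
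\[\chi_0(v)=v_0+\chi(L(u,0)),\qquad \chi_1(v)=v_1,\qquad \chi_2(v)=v_2+\chi(L(0,u)).\]
The middle letter does not depend on $\chi$. We let $\tau_L$ act on $\cA^\Z$ by putting the image of $y_j$ at the positions $3j,3j+1,3j+2$. Thus $\tau_L\sigma=\sigma^3\tau_L$.

\begin{definition}
Let $Y_0=\cA^\Z$, and let $Y_n$ be the union of the sets $\sigma^j\tau_{L_1}\cdots\tau_{L_n}(\cA^\Z)$ over $0\leq j<3^n$ and $L_1,\dots,L_n\in\cL$. From now on, $Y=\bigcap_nY_n$.
\end{definition}

The $Y_n$ form a decreasing sequence of subshifts, and $\tau_L(Y_n)\subseteq Y_{n+1}$ for all $L$. The point of the next lemma is that its words do not depend on $L$.

\begin{lemma}\label{le:simulation}
For $i\in\{0,1\}$ and $w\in W$ there is an element $\tilde\beta_i(w)\in\Lambda$, a product of ten elements of $\beta_0(V)\cup\beta_1(V)$, with the following property. For all $L\in\cL$ and $y\in\cA^\Z$, it preserves $3\Z$ in the $\tau_L(y)$-action. Under the identification $3j\leftrightarrow j$, it acts there as $\beta_i(Lw)$ does in the $y$-action.
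\end{lemma}

\begin{proof}
Put $r_k=\beta_{k\bmod2}(e_{k\bmod3})$. In the $\tau_L(y)$-action, $r_k$ exchanges $\ell$ and $\ell+1$ exactly when $\ell\equiv k\pmod6$. Let $g=r_{3i+1}r_{3i+2}$ and $h=r_{3i+1}r_{3i}$.

Take $j\equiv i\pmod2$. The pair $(3j,3j+3)$ is sent to $(3j,3j+1)$ by $g$, and to $(3j+2,3j+3)$ by $h$. For $u\in U\subset V$, the element $\beta_i(u)$ preserves both of these image pairs. It flips the first if and only if $y_j(L(u,0))=1$, and the second if and only if $y_j(L(0,u))=1$. Hence
\[\tilde\beta_i(u,u')=g^{-1}\beta_i(u)g\cdot h^{-1}\beta_i(u')h\]
preserves $\{3j,3j+3\}$, and flips it if and only if $y_j(L(u,u'))=1$.
\end{proof}

\subsection{Amplification}

For a group $\Gamma$ and a pair $\varphi=(\varphi_0,\varphi_1)$ of homomorphisms from a finite vector space to $\Gamma$, put
\[\eta(\Gamma,\varphi)=\inf_\mu\ \max_{i,v}\ \|\varphi_i(v)\mu-\mu\|_1,\]
where $\mu$ runs over the finitely supported probability measures on $\Gamma$. If $\Gamma$ is amenable, then $\eta(\Gamma,\varphi)=0$ by F\o lner's criterion.

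\begin{lemma}\label{le:amplify}
Let $\varphi_0,\varphi_1\colon V\to\Gamma$ be non-trivial homomorphisms. Define $\psi_i\colon W\to\Gamma^{\cL}$ by $\psi_i(w)=(\varphi_i(Lw))_{L\in\cL}$. If $\eta(\Gamma^\cL,\psi)<1/4$, then $\eta(\Gamma,\varphi)\leq1/64$.
\end{lemma}

\begin{proof}
For $w\neq0$ the vector $Lw$ takes all values in $V$, so $\psi_i$ is injective. Call the sets $\psi_i(W)g$ the \emph{$i$-cosets}. Each has $|W|$ elements. We first find a non-empty finite set $\Psi\subseteq\Gamma^\cL$ such that
\begin{equation}\label{eq:core}
\text{every $0$-coset or $1$-coset meeting $\Psi$ contains at least $|W|/8$ points of $\Psi$.}
\end{equation}

Take a measure witnessing $\eta(\Gamma^\cL,\psi)<1/4$ and write it as an integral of the indicator functions of its level sets. One of these sets, say $\Phi$, satisfies
\[\sum_{i=0,1}\frac1{|W|}\sum_{w\in W}\big|\{g\in\Phi:\psi_i(w)g\notin\Phi\}\big|<\frac{|\Phi|}4 ,\]
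because each cardinality on the left is half of $|\psi_i(w)\Phi\,\triangle\,\Phi|$. Call a coset \emph{light} if it contains fewer than $|W|/2$ points of $\Phi$. A point of $\Phi$ in a light coset contributes more than $1/2$ to the left side. After discarding all such points, we are left with more than $|\Phi|/2$ points, and they meet at most $2|\Phi|/|W|$ cosets of each type.

Now, as long as some coset meets the remaining set in at least one but fewer than $|W|/8$ points, delete those points. Each coset is used at most once, so at most $(4|\Phi|/|W|)(|W|/8)=|\Phi|/2$ points are deleted. What remains is the required set $\Psi$.

The next estimate is the leftover hash lemma \cite{ILL89}. Let $E\subseteq W$ with $|E|\geq|W|/8$, and let $L\in\cL$ be uniformly random. Write $\nu_{E,L}$ for the image under $L$ of the uniform measure on $E$, and $\nu$ for the uniform measure on $V$. Two distinct vectors have the same image with probability $1/|V|$, so
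\[\mathbb{E}\|\nu_{E,L}-\nu\|_2^2=\mathbb{E}\|\nu_{E,L}\|_2^2-\frac1{|V|}\leq\frac1{|E|}.\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:hash}
\mathbb{E}\|\nu_{E,L}-\nu\|_1\leq\sqrt{8|V|/|W|}=2^{-8}.
\end{equation}

Let $\mu_L$ be the image of the uniform measure on $\Psi$ under the projection $g\mapsto g_L$ to the coordinate $L$. Fix $i$ and split $\Psi$ along the $i$-cosets into sets $\psi_i(E)g$. By \eqref{eq:core}, each $E$ has at least $|W|/8$ elements. This expresses $\mu_L$ as a convex combination, with weights independent of $L$, of the images of the $\nu_{E,L}$ under the maps $v\mapsto\varphi_i(v)g_L$. Replacing every $\nu_{E,L}$ by $\nu$ gives a $\varphi_i(V)$-invariant measure $\mu_{L,i}$, and \eqref{eq:hash} yields $\mathbb{E}\|\mu_L-\mu_{L,i}\|_1\leq2^{-8}$.

Hence for some $L$ we have $\|\mu_L-\mu_{L,i}\|_1\leq2^{-7}$ for both values of $i$. Then $\|\varphi_i(v)\mu_L-\mu_L\|_1\leq2^{-6}$ for all $i$ and $v$.
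\end{proof}

\begin{proposition}\label{prop:nonamen}
The group $\Gamma(Y)$ is non-amenable.
\end{proposition}

\begin{proof}
We show by induction that $\eta_n=\eta(\Gamma(Y_n),\beta)\geq1/40$.

By Lemma \ref{le:full}, $\Gamma(Y_0)=\Lambda$. Let $\Lambda_i$ be the set of reduced words that do not begin with a letter of $\beta_i(V)$. Any probability measure gives mass at least $1/2$ to one of the two sets $\Lambda_i$. The translates $\beta_i(v)\Lambda_i$, $v\in V$, are disjoint, so one of them has mass at most $1/|V|$. Thus $\eta_0\geq1/4$.

Suppose that $\eta_{n+1}<1/40$, and let $\mu$ witness this. By the triangle inequality,
\[\|\tilde\beta_i(w)\mu-\mu\|_1<1/4\qquad\text{for all } i,w.\]
Let $\Delta\leq\Gamma(Y_{n+1})$ be generated by the $\tilde\beta_i(w)$. A choice of coset representatives gives a map $\Gamma(Y_{n+1})\to\Delta$ commuting with left multiplication by $\Delta$. By Lemma \ref{le:simulation}, restricting to $3\Z$ in the $\tau_L(y)$-actions, for $L\in\cL$ and $y\in Y_n$, gives a homomorphism
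\[\Delta\longrightarrow\Gamma(Y_n)^\cL,\qquad \tilde\beta_i(w)\longmapsto(\beta_i(Lw))_{L\in\cL}.\]
Pushing $\mu$ forward along these two maps does not increase $\ell^1$-distances. Moreover, $\beta_0(e_1)$ and $\beta_1(e_1)$ are non-trivial in $\Gamma(Y_n)$. So Lemma \ref{le:amplify} gives $\eta_n\leq1/64$, contrary to the induction hypothesis.

An element of $\Lambda$ is trivial in the group of a subshift if and only if it fixes $0$ and $1$ in the $y$-action for all $y$ in that subshift. Fixing $0$ and $1$ is an open condition on $y$. By compactness, each relation of $\Gamma(Y)$ therefore holds in $\Gamma(Y_n)$ for large $n$. A measure witnessing $\eta(\Gamma(Y),\beta)<1/40$ would involve only finitely many relations, and so would lift to a witness for some $\Gamma(Y_n)$. Hence $\eta(\Gamma(Y),\beta)\geq1/40$.
\end{proof}

\section{Absence of free subgroups}\label{sec:nofree}

In this section a \emph{system} is a homeomorphism $T$ of a compact metrizable space $M$, and $B$ is a finite set.

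\subsection{Minimal subsets}

\begin{definition}
A system has \emph{property $(U)$} if there is a continuous $T$-invariant map $\pi$ from $M$ to a compact metrizable space, each fiber of which contains at most one minimal set.
\end{definition}

This property passes to closed invariant subsets. Let $\Z_3$ be the group of $3$-adic integers. For $\omega=(L_1,L_2,\dots)$ in the compact space $\Omega$ of sequences in $\cL$, and for $\theta\in\Z_3$, put
\[Y(\omega,\theta)=\bigcap_{n\geq1}\sigma^{\theta\bmod3^n}\tau_{L_1}\cdots\tau_{L_n}(\cA^\Z).\]
This is a decreasing intersection of non-empty compact sets. The relation $y\in Y(\omega,\theta)$ is closed, and $\sigma Y(\omega,\theta)=Y(\omega,\theta+1)$. By compactness of $\Omega\times\Z_3$, the union of the sets $Y(\omega,\theta)$ is $Y$.

\begin{lemma}\label{le:U}
Let $(M_0,T_0)$ be a minimal system with a continuous map $\theta\colon M_0\to\Z_3$ such that $\theta\circ T_0=\theta+1$. Then the system
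\[M=\{(z,\omega,y):z\in M_0,\ \omega\in\Omega,\ y\in Y(\omega,\theta(z))\},\quad T(z,\omega,y)=(T_0z,\omega,\sigma y),\]
has property $(U)$.
\end{lemma}

\begin{proof}
The middle letter of each substitution is constant, so all sequences in $\tau_{L_1}\cdots\tau_{L_n}(\cA^\Z)$ agree on $[3^{n-1},2\cdot3^{n-1}-1]$. The midpoint of this interval is $\theta_*\bmod3^n$, where $\theta_*=1+3+3^2+\cdots$. Hence $Y(\omega,\theta_*)$ is a single point for every $\omega$.

The map $\theta$ is onto, so we can choose $z_*$ with $\theta(z_*)=\theta_*$. Let $\pi(z,\omega,y)=\omega$. Every minimal subset of $\pi^{-1}(\omega)$ projects onto $M_0$, so it contains the only point of $\pi^{-1}(\omega)$ above $z_*$. Thus any two such subsets coincide.
\end{proof}

\subsection{Actions on strips}

\begin{lemma}\label{le:halfline}
Let $F$ act on $\Z\times B$ so that each generator changes the first coordinate by at most $r\geq1$. Then some non-trivial element of $F$ preserves $R=\N\times B$.
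\end{lemma}

\begin{proof}
Let $w_n$ be a product of $n$ independent uniformly random generators. We use the Varopoulos--Carne bound \cite{Car85}: a symmetric Markov chain goes in $n$ steps from a given state to a given state at graph distance $d$ with probability at most $2\exp(-d^2/2n)$. It shows that $w_n$ changes the first coordinate of some point of $[-rn,rn]\times B$ by more than $n^{2/3}$ with probability $O(n^2\exp(-n^{1/3}/2r^2))$. Points outside $[-rn,rn]\times B$ cannot enter or leave $R$ in $n$ steps.

So for large $n$, with probability at least $1/2$, all points $(i,g)$ of $w_nR\,\triangle\,R$ satisfy $|i|\leq n^{2/3}$. Hence some value of $w_nR$ has probability at least $2^{-O(n^{2/3})}$. Each value of $w_n$ has probability at most $(\sqrt3/2)^n$ by \cite{Kes59}. Therefore $wR=w'R$ for some $w\neq w'$ in $F$.
\end{proof}

\begin{definition}
A \emph{strip rule} on $(M,T)$ consists of continuous maps $\kappa_t\colon M\times B\to[-r,r]\times B$, one for each generator $t$ of $F$. For $z\in M$ it defines a self-map $t_z$ of $\Z\times B$ by
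\[t_z(i,g)=(i+j,g'),\qquad\text{where }(j,g')=\kappa_t(T^iz,g).\]
For a word $w$ in the generators, $w_z$ denotes the corresponding composition.
\end{definition}

The point $w_z(i,g)$ is a locally constant function of $z$, and $w_{Tz}$ is the conjugate of $w_z$ by a unit translation.

\begin{proposition}\label{prop:strips}
Consider a strip rule on a system with property $(U)$, such that for every $z$ the maps $t_z$ define an action of $F$. Then some $w\in F\setminus\{e\}$ satisfies $w_z=\mathrm{id}$ for all $z$.
\end{proposition}

\begin{proof}
Fix $\omega\in\pi(M)$ and a point $z_\omega$ in the unique minimal subset of $\pi^{-1}(\omega)$. By Lemma \ref{le:halfline}, there is $w\neq e$ such that the set
\[O=\{z\in M:w_z(\N\times B)=\N\times B\}\]
contains $z_\omega$. This set is open because $w$ has bounded displacement. Every orbit in $\pi^{-1}(\omega)$ has $z_\omega$ in its closure, so by compactness $\pi^{-1}(\omega)\subseteq\bigcup_{|i|\leq N}T^iO$ for some $N$. By compactness again, this union contains $\pi^{-1}(\Omega_\omega)$ for some open neighborhood $\Omega_\omega$ of $\omega$.

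The set $\pi^{-1}(\Omega_\omega)$ is invariant. So for $z$ in it, the integers $i$ with $T^iz\in O$ meet every interval of $2N+1$ points. For each such $i$, the map $w_z$ preserves $[i,\infty)\times B$. The orbits of $w_z$ thus have at most $(2N+1)|B|$ points, and a fixed power of $w$ acts trivially for all these $z$.

Hence the common kernel of the actions with $z\in\pi^{-1}(\Omega_\omega)$ is a non-trivial normal subgroup of $F$. Finitely many sets $\Omega_\omega$ cover $\pi(M)$, and the corresponding normal subgroups intersect non-trivially.
\end{proof}

\begin{corollary}\label{cor:segments}
Consider a strip rule on a system with property $(U)$. Suppose that $F$ acts on each member of a family of sets $[0,k_\alpha]\times B$, and that there are points $z_\alpha\in M$ such that every generator $t$ agrees with $t_{z_\alpha}$ at the points $(i,g)$ with $r<i<k_\alpha-r$. Then some non-trivial element of $F$ acts trivially on all of these sets.
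\end{corollary}

\begin{proof}
We may assume that the $k_\alpha$ are unbounded, as otherwise a power of $a$ will do. Let $M'$ be the set of limits of sequences of points $T^iz_\alpha$ along which $\min(i,k_\alpha-i)\to\infty$. It is closed and invariant.

For a word $w$, let $O_w$ be the clopen set of those $z$ for which $w_z$ fixes $\{0\}\times B$ pointwise. For each unreduced word $t^{-1}t$, the set $O_{t^{-1}t}$ contains $T^iz_\alpha$ whenever $2r<i<k_\alpha-2r$, so it contains $M'$. The rule therefore defines actions of $F$ for all $z\in M'$. Proposition \ref{prop:strips} gives $w\neq e$ with $M'\subseteq O_w$.

By compactness there is $N$ such that $T^iz_\alpha\in O_w$ whenever $N\leq i\leq k_\alpha-N$. We may take $N$ larger than $r$ times the length of $w$. Then $w$ moves at most $2N|B|$ points of each set $[0,k_\alpha]\times B$, so a power of $w$ acts trivially on all of them.
\end{proof}

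\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Let $G$ and $X$ be as in the theorem. We treat (a) and (b) together. As the action is free, we can put $\dd(x,gx)=|g|$, with distance $\infty$ between different orbits. Balls and distances in $X$ refer to $\dd$. We write $\varrho$ for a fixed metric inducing the topology of whichever compact space is under discussion.

\subsection{Paths and colorings}

Let $\cG\subseteq X^\Z$ be the set of sequences $\xi=(p_ix)_{i\in\Z}$, where $x\in X$ and $(p_i)$ is a geodesic. It is non-empty, closed and shift-invariant. We define a subshift $Y_*$ and a system $(M,T)$. In both cases $T$ shifts sequences in $\cG$ and $\cA^\Z$, and adds $1$ in $\Z/2\Z$ and $\Z_3$.
\begin{itemize}
\item In case (a), let $Y_*=\cA^\Z$ and $M=\cG\times\Z/2\Z\times\cA^\Z$.
\item In case (b), let $Y_*=Y$. Choose a minimal subset $M_0$ of $\cG\times\Z/2\Z\times\Z_3$, and let $M$ be the system of Lemma \ref{le:U}. It has property $(U)$.
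\end{itemize}
A point $z\in M$ has coordinates $\xi\in\cG$, $\varepsilon\in\Z/2\Z$ and $y\in Y_*$. Every $y\in Y_*$ occurs together with $\varepsilon=0$. In case (b) this is because $M_0$ projects onto the minimal system $\Z/2\Z\times\Z_3$. Define continuous maps on $M$ by
\[x(z)=\xi_0,\qquad\gamma(z)=(s,\varepsilon,y_0),\quad\text{where } s\in S\text{ and }\xi_1=s\xi_0.\]
Our set of colors is $\cC=(S\times\Z/2\Z\times\cA)\sqcup\{*\}$. Fix a sequence $(z_n)_{n\geq1}$ in $M$ such that every point of $M$ is the limit of a subsequence.

We will choose integers $1=q_1\leq q_2\leq\cdots$ inductively. Suppose that $q_n$ has been chosen. Write $x(T^iz_n)=p_{n,i}\,x(z_n)$ with $p_{n,i}\in G$. Take a clopen neighborhood $A_n$ of $x(z_n)$, and call the sequences
\[(p_{n,0}\,x,\ p_{n,1}\,x,\ \dots,\ p_{n,n}\,x),\qquad x\in A_n,\]
the \emph{paths of level $n$}. By freeness and continuity we can take $A_n$ so small that
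\begin{enumerate}[noitemsep,label=(A\arabic*)]
\item distinct paths of level $n$ are at distance greater than $q_n$;
\item the sets $p_{n,i}A_n$, $0\leq i\leq n$, have $\varrho$-diameter less than $1/n$.
\end{enumerate}

\begin{definition}
We define the \emph{$m$-active} paths by downward induction on the level. All paths of level $m$ are $m$-active. A path of level $k<m$ is $m$-active if it is at distance greater than $q_k$ from all $m$-active paths of levels $k+1,\dots,m$. For $0\leq n\leq m$, let $Q_{m,n}$ be the union of the $m$-active paths of levels $n+1,\dots,m$.
\end{definition}

In particular $Q_{m,m}=\varnothing$, and
\begin{equation}\label{eq:separated}
\text{distinct $m$-active paths in $Q_{m,n}$ are at distance greater than $q_{n+1}$.}
\end{equation}
Define $c_m\colon X\to\cC$ by giving the color $\gamma(T^iz_k)$ to the $i$th vertex of each $m$-active path of level $k$, for $0\leq i<k$, and the color $*$ to all other points. Put $D_n=\sum_{j=1}^n(j+q_j)$.

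\begin{lemma}\label{le:local}
Fix $n$. For $m\geq n$, the color $c_m(x)$ is a function, independent of $m$, of the following data for $g\in B_{D_n}$: which of $A_1,\dots,A_n$ contain $gx$; whether $gx\in Q_{m,n}$; and, if so, its color. In particular $c_n$ is continuous, and $c_m(x)=c_n(x)$ whenever $\dd(x,Q_{m,n})>D_n$.
\end{lemma}

\begin{proof}
We show for $k=n,n-1,\dots,0$ that the data within distance $\sum_{k<j\leq n}(j+q_j)$ determine whether $x\in Q_{m,k}$ and, if so, its color. This is trivial for $k=n$. A point $x$ belongs to $Q_{m,k-1}$ if and only if it belongs to $Q_{m,k}$, or it lies on a path of level $k$ whose $q_k$-neighborhood misses $Q_{m,k}$. Such a path, and the position of $x$ on it, are determined by $A_k\cap B_kx$. Its $q_k$-neighborhood lies in $B_{k+q_k}x$. This gives the induction step. Finally, points outside $Q_{m,0}$ have color $*$.
\end{proof}

Let $\widehat X=X\times\cC^G$ with the diagonal action, which is free. The map
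\[\Phi_n\colon X\longrightarrow\widehat X,\qquad x\longmapsto\big(x,(c_n(gx))_{g\in G}\big)\]
is an equivariant embedding. We denote its image by $X_n$. It depends only on the choices made at levels $1,\dots,n$.

\subsection{Choice of the parameters}

A \emph{candidate} is a family $f=(f^t)$ of locally constant maps $\widehat X\to G$, one for each generator $t$ of $F$. It defines self-maps $\hat x\mapsto f^t(\hat x)\hat x$ of $\widehat X$. Composing these along a word $w$ gives a map $\hat x\mapsto f^w(\hat x)\hat x$, with $f^w$ locally constant.

We call $f$ \emph{valid} on a closed invariant set if that set lies in the clopen set where $f^{t^{-1}t}=e$ for all generators $t$. In this case $f$ defines a homomorphism from $F$ to the full group of that set. There are countably many candidates. List them as $f_1,f_2,\dots$, each one appearing infinitely often.

Suppose that $X_n$ has been constructed. By minimality and compactness of $X$, there is $r_n$ such that
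\begin{enumerate}[noitemsep,label=(R\arabic*)]
\item if $\hat x=(x,c)$ satisfies $c(g)=c_n(gx)$ for all $g\in B_{r_n}$, then every point of $X_n$ is within $\varrho$-distance $1/n$ of $B_{r_n}\hat x$;
\item every ball of radius $r_n$ in $X$ contains the $1$-neighborhood of a path of level $n$.
\end{enumerate}
Put $R_n=r_n+D_n$.

Next suppose that we are in case (b) and that $f_n$ is valid on $X_n$. The resulting homomorphism $F\to[[G\acts X_n]]\cong[[G\acts X]]$ is not injective. Choose $a_n,b_n$ in its kernel that freely generate a free group. Choose $\ell_n$ such that, for $w\in\{a_n^{\pm1},b_n^{\pm1}\}$, the value $f_n^w(x,c)$ lies in $B_{\ell_n}$ and depends only on $x$ and $c|_{B_{\ell_n}}$. Put $E_n=\ell_n+D_n$. In all other situations put $E_n=0$.

With $K$ from Lemma \ref{le:escape}, we set
\[q_{n+1}=\max\{q_n,\ 2(K(R_n)+R_n),\ 3E_n\}.\]
This completes the induction.

\begin{definition}
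Let $\Sigma\subseteq\widehat X$ be the set of limits of sequences $\hat x_j\in X_{m_j}$ with $m_j\to\infty$.
\end{definition}

The set $\Sigma$ is non-empty, closed and invariant. By compactness, each of its neighborhoods contains $X_m$ for all large $m$.

\begin{lemma}\label{le:goodball}
For $m>n$ and $x\in X$ there is a point $x'$ with $\dd(x,x')\leq K(R_n)$ such that $c_m=c_n$ on $B_{r_n}x'$.
\end{lemma}

\begin{proof}
By \eqref{eq:separated}, the ball of radius $K(R_n)+R_n$ around $x$ meets at most one of the paths making up $Q_{m,n}$. Lemma \ref{le:escape} then gives $x'$ with $\dd(x,x')\leq K(R_n)$ and $\dd(x',Q_{m,n})>R_n$. Now apply Lemma \ref{le:local}.
\end{proof}

\begin{proposition}\label{prop:minimal}
$\Sigma$ is a minimal Cantor extension of $X$.
\end{proposition}

\begin{proof}
Let $m>n$ and $\hat x\in X_m$. By Lemma \ref{le:goodball} and (R1), every point of $X_n$ is at $\varrho$-distance at most $1/n$ from $B_{r_n+K(R_n)}\hat x$. This is a closed condition on $\hat x$, so it holds for all $\hat x\in\Sigma$ and all $n$. Hence every orbit in $\Sigma$ is dense in $\Sigma$.

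The projection $\Sigma\to X$ is onto because $X$ is minimal. Finally, $\Sigma$ is metrizable and totally disconnected, and an infinite compact minimal space has no isolated points.
\end{proof}

\subsection{Subgroups of the full group}

\begin{proposition}\label{prop:large}
Some subgroup of $[[G\acts\Sigma]]$ maps onto $\Gamma(Y_*)$.
\end{proposition}

\begin{proof}
Consider the compact invariant set $\overline X=\Sigma\cup\bigcup_mX_m$. Whenever $\hat x=(x,c)\in\overline X$ has $c(e)=(s,i,\chi)$, draw an edge from $\hat x$ to $s\hat x$ with parity $i$ and label $\chi$. In $X_m$ these are the edges of the $m$-active paths, so every point lies on at most one edge of each parity. This condition is closed, so it holds throughout $\overline X$.

Let $\beta_i(v)$ exchange the endpoints of all edges of parity $i$ whose label satisfies $\chi(v)=1$. This defines a homomorphism $\Lambda\to[[G\acts\overline X]]$. It suffices to show that any $w\in\Lambda$ that is non-trivial in $\Gamma(Y_*)$ moves a point of $\Sigma$.

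Let $w$ have length $k$, and suppose that it moves $j$ in the $y$-action, where $y\in Y_*$. After shifting by an even integer, we may assume that $j>k$. Take $z\in M$ with coordinates $y$ and $\varepsilon=0$. For infinitely many $n>j+k$ we have $\gamma(T^iz_n)=\gamma(T^iz)$ for $0\leq i\leq j+k$. For these $n$, the element $w$ moves the $j$th vertex of each path of level $n$ in $X_n$. The set of points moved by $w$ is closed, so it meets $\Sigma$.
\end{proof}

\begin{proposition}\label{prop:nofree}
In case (b), the group $[[G\acts\Sigma]]$ has no free subgroups.
\end{proposition}

\begin{proof}
Consider a homomorphism $F\to[[G\acts\Sigma]]$. Extend the cocycles of the generators to a candidate $f$. It is valid on $\Sigma$, and hence on $X_m$ for all large $m$. Fix $n$ such that $f_n=f$ and $f$ is valid on $X_m$ for all $m\geq n$. Put $F'=\langle a_n,b_n\rangle$, $E=E_n$ and $B=B_E$.

For each $m\geq n$, the group $F'$ acts on $X$ through the identification $\Phi_m$. We call this the $m$th action. The $n$th action is trivial. We will find $w\in F'\setminus\{e\}$ that is trivial in all of them. Then $f^w=e$ on $\bigcup_{m\geq n}X_m$, hence on $\Sigma$, and our homomorphism is not injective.

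\medskip
\emph{Step 1: the actions are supported near single paths.}
By Lemma \ref{le:local} and the choice of $\ell_n$, there is a finite clopen partition $\cP$ of $X$ with the following property. In the $m$th action, each of $a_n^{\pm1},b_n^{\pm1}$ moves $x$ by an element of $B$ which is a function, independent of $m$, of
\begin{equation}\label{eq:data}
\text{the atom of $\cP$ containing $x$, and the colored set }\{g\in B:gx\in Q_{m,n}\}.
\end{equation}
If this set is empty, then the data are the same as in the $n$th action, so $x$ is fixed. Thus only points of the sets $BP$ can move, where $P$ is an $m$-active path of level greater than $n$.

By \eqref{eq:separated} and $q_{n+1}\geq3E$, these sets are at mutual distance greater than $E$. Hence each $BP$ is $F'$-invariant. Moreover, for $x\in BP$ no path other than $P$ contributes to \eqref{eq:data}.

\medskip
\emph{Step 2: near a path, the action follows a strip rule.}
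Let $P=(x_0,\dots,x_k)$ be an $m$-active path of level $k>n$. Give $x\in BP$ the coordinates $(i,g)\in[0,k]\times B$, where $x=gx_i$ and $i$ is as small as possible. Transport the action of $F'$ to $[0,k]\times B$, letting the unused pairs be fixed.

Put $r=\lambda(3E)$. By \eqref{eq:proper}, all vertices $x_j$ within distance $3E$ of $x_i$ satisfy $|j-i|\leq r$. Only these vertices are needed to decide whether $(i,g)$ is used, to find the colored set in \eqref{eq:data} for $gx_i$, and to find the coordinates of the image of $gx_i$ under a generator. Their positions relative to $x_i$ are recorded by the $S$-components of the colors.

So let $r<i<k-r$, and let $(i',g')$ be the image of $(i,g)$ under a given generator. Then $|i'-i|\leq r$, and $(i'-i,g')$ is a function, independent of $m$ and $P$, of
\[g,\qquad\text{the atom containing }gx_i,\qquad\big(\gamma(T^{i+j}z_k)\big)_{|j|\leq r}.\]
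By (A2) there is $k_0$, depending only on $\cP$ and $B$, such that for $k\geq k_0$ the points $gx_i$ and $g\,x(T^iz_k)$ always lie in the same atom. Thus for $k\geq k_0$, the pair $(i'-i,g')$ is determined by $g$ and the values at $T^iz_k$ of finitely many fixed locally constant functions on $M$. Assigning $(0,g)$ to the combinations of values that never occur, we obtain a single strip rule on $M$ that describes all these actions for $r<i<k-r$.

\medskip
Since $M$ has property $(U)$, Corollary \ref{cor:segments} applied to $F'$ gives $w\neq e$ that acts trivially on $BP$, for every $m$ and every $P$ as above of level at least $k_0$. The remaining sets $BP$ have at most $k_0|B|$ points. So a power of $w$ is trivial in all the actions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:minimal}, $\Sigma$ is a minimal Cantor extension of $X$. In case (a), Proposition \ref{prop:large} and Lemma \ref{le:full} give a subgroup of $[[G\acts\Sigma]]$ that maps onto $V*V$, and any free subgroup of $V*V$ lifts to it. In case (b), the full group is non-amenable by Propositions \ref{prop:large} and \ref{prop:nonamen}, and it has no free subgroups by Proposition \ref{prop:nofree}.
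\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:C}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose a decreasing sequence of finite index normal subgroups $G_j$ with trivial intersection, and let $X=\varprojlim G/G_j$. This is a Cantor space on which $G$ acts freely and minimally, preserving a metric $\varrho$.

The structure of its full group is well known, see \cite{CM16}. The cocycles of finitely many given elements all factor through $G/G_j$ for some $j$. The group that these elements generate permutes the fibers of $X\to G/G_j$, and the kernel of this permutation action embeds in a finite power of $G_j$. Hence $[[G\acts X]]$ has no free subgroups, and Theorem \ref{thm:B}(b) applies.

It remains to see that $\Sigma$ is a subshift. We show that its projection to $\cC^G$ is injective. A coloring $c\in\cC^G$ defines a directed graph on $G$, with an edge from $g$ to $sg$ when $c(g)$ has first component $s$. Call $g$ an \emph{$n$-start} if it is the first vertex of a component that is a directed path with exactly $n$ edges. This is a clopen condition on $c$.

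For $(x,c)\in X_m$ with $m>n$, every $n$-start $g$ satisfies $gx\in A_n$. By Lemma \ref{le:goodball} and (R2), there is an $n$-start in $B_{r_n+K(R_n)}$. Both statements pass to $\Sigma$. So if $(x,c)$ and $(x',c)$ lie in $\Sigma$, then for each $n$ there is $g$ with $gx,gx'\in A_n$. By (A2) and the invariance of $\varrho$, we get $\varrho(x,x')<1/n$ for all $n$. Hence $x=x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The virtually cyclic case is \cite[Theorem 1]{Sz18}. Let $G$ be locally finite. Any finitely many elements of a full group are piecewise given by a finite subgroup of $G$, and so preserve each of its orbits. They generate a subgroup of a product of symmetric groups of bounded degree, and such a product is locally finite. Thus the full group is locally finite, hence amenable.

Now let $G$ be neither locally finite nor virtually cyclic. For $g\neq e$, the maps $c\colon G\to\{0,1,2\}$ with $c(gh)\neq c(h)$ for all $h$ form a non-empty subshift in which $g$ has no fixed point. A minimal subset $X$ of the product of these subshifts is therefore free. If $G$ is countable, then $X$ is a Cantor space and Theorem \ref{thm:B}(a) finishes the proof.

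If $G$ is uncountable, let $G_0$ be the union of a strictly increasing sequence of infinite finitely generated subgroups. It is countable, and neither locally finite nor virtually cyclic. Take a minimal free $G_0$-space $\Sigma_0$ whose full group has a free subgroup. The group $G$ acts by right translation of the argument on the non-empty compact space
\[I=\{\phi\colon G\to\Sigma_0\ :\ \phi(hg)=h\phi(g)\text{ for all }h\in G_0,\ g\in G\}.\]
Let $C$ be a minimal subset of $X\times I$. The action of $G$ on $C$ is free. The map $(x,\phi)\mapsto\phi(e)$ is $G_0$-equivariant, so it sends $C$ onto $\Sigma_0$. Pulling back cocycles embeds $[[G_0\acts\Sigma_0]]$ in $[[G\acts C]]$.
\end{proof}

\end{document}
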